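\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{propos}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title[The corona problem in $\ell^p_A$]{The corona problem and spectra of multipliers of $\ell^p_A$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_p^+$ be the multiplier algebra of the space $\ell^p_A$ of power series with $p$-summable coefficients. The corona theorem holds in $M_1^+$ (Wiener) and in $M_2^+$ (Carleson). We prove that it fails for every $p\in(1,\infty)$, $p\ne2$, and find the sharp smoothness condition that restores it: the theorem holds for H\"older data of order $\alpha$ if and only if $\alpha>|1/p-1/2|$. It also fails for data that are multipliers of all the spaces $\ell^q_A$, $1<q<\infty$. Finally, for the same $p$ we describe all possible spectra: a compact plane set is the spectrum of a nonconstant multiplier of $\ell^p_A$ if and only if it is connected and has an interior point.
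\end{abstract}

\maketitle

\section{Introduction and main results}

The spaces $\ell^p_A$, $1\le p<\infty$, consist of the functions $f(z)=\sum_{k\ge0}c_kz^k$ on the unit disk $\D$ with $\|f\|_p:=\|(c_k)\|_{\ell^p}<\infty$. The operators commuting with the shift on $\ell^p_A$ form the Banach algebra of {\it multipliers}
$$
M_p^+=\{f:\ f\ell^p_A\subset\ell^p_A\},\qquad \|f\|_{M_p}:=\sup_{\|x\|_p\le1}\|fx\|_p .
$$
These algebras connect the Wiener algebra $M_1^+=\ell^1_A$ with $M_2^+=H^\infty$. They have been studied by Nikolski \cite{N66}, Vinogradov \cite{V74,V80}, Verbitskii \cite{Ver}, Lebedev \cite{L} and others (see \cite[Chapter~12]{CMR} and \cite{CF}).

\begin{definition}
Functions $f_1,\dots,f_n\in M_p^+$ are {\rm corona data} if $\inf_{\D}\sum_j|f_j|>0$. The {\rm corona theorem holds} in $M_p^+$ if for all corona data there are $g_1,\dots,g_n\in M_p^+$ with
\begin{equation}\label{bezout}
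f_1g_1+\dots+f_ng_n=1.
\end{equation}
\end{definition}

Equivalently, $\D$ is dense in the maximal ideal space of $M_p^+$. For $p=1$ this is the Wiener--Gelfand theorem, and for $p=2$ it is Carleson's theorem \cite{C}. As far as we know, the question has remained open for all other $p$, even for $n=1$, when it asks whether the spectrum of a multiplier is the closure of its range. The aim of this paper is to answer it in the negative, and to determine both the smoothness needed for a positive answer and the sets that occur as spectra.

Our examples are sums of polynomial blocks that act at widely separated scales. A sharp function estimate shows that such a sum is a multiplier as soon as the blocks satisfy a uniform bound. This leaves enough freedom to prescribe the spectrum block by block, while keeping the values of the sum as small as we wish.

Let us recall the closest earlier results. Spectrum outside the closure of the range was discovered for measures by Wiener and Pitt \cite{WP}. For two-sided Fourier multipliers of $L^p$, $p\neq2$, including continuous multipliers of $\ell^p(\Z)$, the phenomenon is due to Igari \cite{I1,I2} and Zafran \cite{Z}; see \cite{N99} for a quantitative theory of such ``invisible'' spectra. One cannot get elements of $M_p^+$ by taking analytic parts of two-sided examples, because the analytic part of a multiplier need not be bounded. Among spaces of analytic functions on $\D$, the corona theorem is known to fail for the multipliers of certain specially constructed weighted Hardy spaces \cite{AHMR}. In the positive direction, Hirschman \cite{H} proved that H\"older functions of order greater than $|1/p-1/2|$ are multipliers, and his argument also solves \eqref{bezout} for such data. Our first theorem shows that this cannot be improved.

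For $1<p<\infty$ we put
$$
r:=\min(p,p'),\qquad a:=\Bigl|\frac1p-\frac12\Bigr|=\frac1r-\frac12,
$$
where $1/p+1/p'=1$. Recall that $M_p^+\subset\ell^r_A$. For $0<\alpha<1$, let $\Lambda_\alpha$ be the Banach algebra of functions analytic in $\D$ and continuous in $\cD$ such that
$$
\|f\|_{\Lambda_\alpha}:=\|f\|_{H^\infty}+\sup_{z,w\in\T,\ z\ne w}\frac{|f(z)-f(w)|}{|z-w|^\alpha}<\infty .
$$

\begin{theorem}\label{t1}
Let $1<p<\infty$, $p\ne2$, and $0<\alpha<1$. Then the four assertions below are equivalent:

(i) equation \eqref{bezout} is solvable in $M_p^+$ for all corona data from $M_p^+\cap\Lambda_\alpha$;

(ii) $1/f\in M_p^+$ whenever $f\in M_p^+\cap\Lambda_\alpha$ has no zeros in $\cD$;

(iii) $1/f\in\ell^r_A$ whenever $f\in M_p^+\cap\Lambda_\alpha$ and $\|1-f\|_{H^\infty}\le1/2$;

(iv) $\alpha>|1/p-1/2|$.

\noindent In particular, the corona theorem fails in $M_p^+$.
\end{theorem}

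Instead of smoothness, one may assume that the data are multipliers for a wider range of exponents. This does not help either.

\begin{theorem}\label{t2}
For all $1<r<2$ and $0<\varepsilon<1$ there is $f\in\bigcap_{1<q<\infty}M_q^+$ such that $\|1-f\|_{H^\infty}<\varepsilon$ and $1/f\notin\ell^r_A$.
\end{theorem}

The {\it joint spectrum} $\sigma(f;M_p^+)$ of $f=(f_1,\dots,f_n)$ is the set of $\lambda\in\C^n$ for which the functions $f_j-\lambda_j$ generate a proper ideal of $M_p^+$. The corona theorem would say that it equals $\overline{f(\D)}$. In fact, an arbitrary continuum can be attached to the range.

\begin{theorem}\label{t3}
Let $1<p<\infty$, $p\ne2$. Let $g=(g_1,\dots,g_n)$ be a tuple of polynomials, let $K\subset\C^n$ be a compact connected set containing $g(1)$, and let $\varepsilon>0$. Then there are $f_1,\dots,f_n\in M_p^+\cap\Lambda_a$ such that $\|f_j-g_j\|_{\Lambda_a}<\varepsilon$ for all $j$ and
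$$
\sigma(f;M_p^+)=f(\cD)\cup K .
$$
\end{theorem}

For $n=1$ the set $\sigma(f;M_p^+)$ is the spectrum of the operator $x\mapsto fx$ on $\ell^p_A$. We thus obtain a complete list of the spectra of analytic Toeplitz operators on $\ell^p$.

\begin{theorem}\label{t4}
Let $1<p<\infty$, $p\ne2$. A compact set $K\subset\C$ is the spectrum of a nonconstant $f\in M_p^+$ if and only if $K$ is connected and has an interior point. In this case $f$ can be chosen in $\Lambda_a$, with values in any prescribed open disk contained in $K$.
\end{theorem}

All spaces are complex. The symbol $\|\cdot\|_q$ always denotes the $\ell^q$-norm of a sequence or of the Taylor coefficients of a function. The implied constants in $\lesssim$ depend only on the exponents and on the objects that are fixed in a given proof.

\section{Preliminaries and auxiliary results}

\subsection{Multipliers and characters}

The following facts are standard (see \cite{N66} and \cite[Chapter~12]{CMR}). The norm $\|f\|_{M_p}$ equals the norm on $\ell^p(\Z)$ of the convolution $x\mapsto f*x$ with the Taylor coefficients of $f$. Hence $M_p^+=M_{p'}^+$ isometrically and, by the Riesz--Thorin theorem,
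\begin{equation}\label{norms}
\max(\|f\|_r,\|f\|_{H^\infty})\le\|f\|_{M_p}\le\|f\|_1^{2a}\|f\|_{H^\infty}^{1-2a}\le\|f\|_1 .
\end{equation}
The closed balls of $M_p^+$ are closed under locally uniform convergence in $\D$. For $L\in\mathbb N$ we have
$$
\|f(z^L)\|_{M_p}=\|f\|_{M_p},\qquad \|f(z^L)\|_{\Lambda_\alpha}\le L^\alpha\|f\|_{\Lambda_\alpha}.
$$
Let $\langle\cdot,\cdot\rangle$ be the bilinear pairing of Taylor coefficients. For polynomials with $\deg u,\deg\tilde u<L$,
\begin{equation}\label{tensor}
\begin{gathered}
\|u(z)v(z^L)\|_q=\|u\|_q\|v\|_q,\\
\langle u(z)v(z^L),\tilde u(z)\tilde v(z^L)\rangle=\langle u,\tilde u\rangle\langle v,\tilde v\rangle .
\end{gathered}
\end{equation}

By Gelfand theory, $\sigma(f;M_p^+)$ is the compact set of all points $(\chi(f_1),\dots,\chi(f_n))$, where $\chi$ is a character of $M_p^+$. It contains $\overline{f(\D)}$. For every character, $\chi(z)\in\cD$ and $\chi(Q)=Q(\chi(z))$ for all polynomials $Q$.

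\subsection{Polynomials with small H\"older norm}

The combination of Rudin--Shapiro polynomials with interpolation is a classical source of multipliers (cf. \cite{FG,Z}). We need a version that works at the critical exponent $a$.

\begin{lemma}\label{RS}
Let $1<p<\infty$, $p\ne2$. For every $\delta>0$ there is a polynomial $\psi$ such that
$$
\psi(0)=0,\qquad \tfrac12\le\|\psi\|_r\le\|\psi\|_{M_p}\le2,\qquad\|\psi\|_{\Lambda_a}<\delta .
$$
\end{lemma}

\begin{proof}
Let $R_j$ be the Rudin--Shapiro polynomial of degree $2^j-1$. Its coefficients are $\pm1$, and $\|R_j\|_{H^\infty}\le2^{(j+1)/2}$. For $J\ge2$ put $\omega=e^{2\pi i/J}$ and $W(z)=J^{-2}(1+z+\dots+z^{J-1})^2$. Since $\|W\|_1=1$ and $\deg W<2J$, we have $\|W\|_r\ge\frac12J^{1/r-1}$. Parseval's identity on $\Z/J\Z$ gives $\sum_{j=1}^J|W(\omega^jz)|=1$ for $z\in\T$. Define
$$
\Psi_\xi(z)=\sum_{j=1}^J2^{-j\xi}\,W(\omega^jz)\,z^{2^{j+1}J}R_j(z^{2J}),\qquad \tfrac12\le\operatorname{Re}\xi\le1 .
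$$
Then $\|\Psi_\xi\|_{H^\infty}\le\sqrt2$ if $\operatorname{Re}\xi=\frac12$, and $\|\Psi_\xi\|_1\le J$ if $\operatorname{Re}\xi=1$. By Stein's interpolation theorem, $\Psi:=\Psi_{1/r}$ satisfies $\|\Psi\|_{M_p}=\|\Psi\|_{M_r}\le2J^{2a}$.

The exponents in the $j$th summand lie in $[2^{j+1}J,2^{j+2}J)$. These intervals are disjoint, so by \eqref{tensor},
$$
\|\Psi\|_r=J^{1/r}\|W\|_r\ge\tfrac12J^{2a}.
$$
The $j$th summand of $\Psi$ is bounded by $\sqrt2\,2^{-ja}$ on $\cD$. Hence $\|\Psi\|_{H^\infty}\lesssim1$ and, by Bernstein's inequality,
$$
|\Psi(z)-\Psi(w)|\lesssim\sum_{j\ge1}2^{-ja}\min(1,2^jJ|z-w|)\lesssim J^a|z-w|^a .
$$
Thus $\psi=J^{-2a}\Psi$ has $\|\psi\|_{\Lambda_a}\lesssim J^{-a}$, and it suffices to take $J$ large.
\end{proof}

\subsection{Sums of blocks}\label{s.blocks}

We consider integers $1=N_0<N_1<\dots$ and polynomials
\begin{equation}\label{phi}
\varphi_m(z)=\frac1{k_m}\sum_{k=0}^{k_m-1}(\bar\zeta_mz)^k,\qquad \zeta_m^{k_m}=1,\quad\zeta_m\ne1,\quad m\ge1 .
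\end{equation}
The numbers $\rho_m=|1-\zeta_m|$, with $\rho_0=1$, are always required to satisfy
\begin{equation}\label{adm}
\rho_m\le\min\bigl(\rho_{m-1}/3,\ 2^{-m-1}N_{m-1}^{-2}\bigr),\qquad k_m\ge2^{m+2}/\rho_m .
\end{equation}

\begin{definition}
A {\rm block of order $m$} is a polynomial $\varphi_mh$ of degree at most $N_m$, where $h$ is a polynomial.
\end{definition}

These objects will be chosen in the order $\varphi_1,N_1,\varphi_2,N_2,\dots$ Condition \eqref{adm} can be met at each step, and $N_m$ can be taken as large as we like once $\varphi_m$ is known.

We have $(1-z)\varphi_m=(1-z^{k_m})/k_m+(\bar\zeta_m-1)z\varphi_m$. Therefore
\begin{equation}\label{phi1}
\|\varphi_m\|_1=1,\qquad\varphi_m(1)=0,\qquad\|(1-z)\varphi_m\|_1\le2^{-m}N_{m-1}^{-2}.
\end{equation}
The disks $\{|z-\zeta_m|<\rho_m/2\}$ are pairwise disjoint and shrink to the point $1$. At points of $\cD$ outside the $m$th disk, $|\varphi_m|\le4/(k_m\rho_m)\le2^{-m}$. Consequently,
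\begin{equation}\label{phi2}
\sum_{m\ge1}|\varphi_m(z)|\le2,\qquad z\in\cD,
\end{equation}
and the series converges locally uniformly in $\D$.

In part (c) of the next lemma we bound a sharp function by an $L^2$-term and the supremum of the individual pieces, and then replace the supremum by an $\ell^p$-sum. This is the technique used for Haar expansions by Astashkin and Terekhin \cite[Proposition~2]{AT}; for related estimates of Fourier multipliers, see Seeger \cite{S}.

\begin{lemma}\label{blocks}
Let $1<p<\infty$, and let $F_m=\varphi_mh_m$ be a block of order $m$, $m=1,2,\dots$ Then

(a) $\|(1-z)F_m\|_{M_p}\le2^{-m}\|h_m\|_{M_p}$;

(b) $\|F_lF_m\|_{M_p}\le2^{-m}\|h_l\|_{M_p}\|h_m\|_{M_p}$ for $l<m$;

(c) if $H:=\sup_m\|h_m\|_{M_p}<\infty$, then $\sum_mF_m$ converges locally uniformly in $\D$ and $\|\sum_mF_m\|_{M_p}\le C_pH$, where $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
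Part (a) follows from \eqref{phi1}. For (b), write $F_l=(1-z)Q$. The polynomial $Q$ has at most $N_l$ coefficients, and each is a sum of at most $N_l$ coefficients of $F_l$. Hence $\|Q\|_1\le N_{m-1}^2\|h_l\|_{M_p}$, and \eqref{phi1} applies again.

In (c), the convergence and the case $p=2$ follow from \eqref{phi2}. We may therefore assume that $p>2$ and that only finitely many $h_m$ are nonzero. Let $\mathcal M$ be the uncentered Hardy--Littlewood maximal operator on $\Z$. Put
$$
y^\sharp(t)=\sup_{I\ni t}\,\inf_{c\in\C}\frac1{|I|}\sum_{s\in I}|y(s)-c|,
$$
where $I$ runs over finite intervals of $\Z$. The Fefferman--Stein inequality \cite{FS} states that $\|y\|_p\lesssim\|y^\sharp\|_p$ for finitely supported $y$.

Take a finitely supported $x$, and let $y_m=F_m*x$ and $y=\sum_my_m$. Set
$$
Y_1(s)=\sup_m|y_m(s)|,\qquad Y_2(s)=\sum_mN_{m-1}|y_m(s)-y_m(s-1)| .
$$
Given $I\ni t$, choose $k\ge1$ with $N_{k-1}\le|I|<N_k$. Split $y=u+y_k+v$, where $u=\sum_{m<k}y_m$ and $v=\sum_{m>k}y_m$.

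The polynomial $\sum_{m<k}F_m$ has degree at most $|I|$ and is bounded by $2H$ on $\T$. The values of $u$ on $I$ thus depend only on the values of $x$ on $I'=I\cup(I-|I|)$. By Plancherel's theorem,
$$
\frac1{|I|}\sum_I|u|\le2H\Bigl(\frac1{|I|}\sum_{I'}|x|^2\Bigr)^{1/2}\le3H\bigl(\mathcal M|x|^2(t)\bigr)^{1/2}.
$$
The mean of $|y_k|$ over $I$ is at most $\mathcal MY_1(t)$. Since $|I|\le N_{m-1}$ for $m>k$, the oscillation of $v$ on $I$ is at most
$$
\sum_{s\in I}|v(s)-v(s-1)|\le\frac1{|I|}\sum_IY_2\le\mathcal MY_2(t).
$$
Therefore $y^\sharp\le3H(\mathcal M|x|^2)^{1/2}+\mathcal MY_1+\mathcal MY_2$. As $p>2$, it follows that
$$
\|y\|_p\lesssim H\|x\|_p+\|Y_1\|_p+\|Y_2\|_p .
$$

By \eqref{phi1}, $\|Y_2\|_p\le H\|x\|_p$. The map $x\mapsto(\varphi_m*x)_m$ has norm at most $2$ from $\ell^2(\Z)$ to $\ell^2(\mathbb N\times\Z)$ by \eqref{phi2}, and norm at most $1$ between the corresponding $\ell^\infty$-spaces. Interpolating, we get
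$$
\|Y_1\|_p^p\le\sum_m\|y_m\|_p^p\le H^p\sum_m\|\varphi_m*x\|_p^p\le(2H)^p\|x\|_p^p ,
$$
which proves (c).
\end{proof}

From now on, $1<p<\infty$ and $p\ne2$.

\section{Case $\alpha>|1/p-1/2|$}

This case is essentially due to Hirschman \cite{H}. We include the short proof.

\begin{propos}\label{smooth}
If $a<\alpha<1$ and $f_1,\dots,f_n\in\Lambda_\alpha$, then $f_j\in M_p^+$ and $\sigma(f;M_p^+)=f(\cD)$.
\end{propos}

\begin{proof}
If $\deg Q<N$, then $\|Q\|_1\le N^{1/2}\|Q\|_{H^\infty}$, so \eqref{norms} gives $\|Q\|_{M_p}\le N^a\|Q\|_{H^\infty}$. The Fej\'er mean $Q_k$ of $f_j$ of order $2^k$ satisfies $\|f_j-Q_k\|_{H^\infty}\lesssim2^{-k\alpha}$. Hence $\|Q_{k+1}-Q_k\|_{M_p}\lesssim2^{k(a-\alpha)}$, and $Q_k\to f_j$ in $M_p^+$. Thus $\chi(f_j)=f_j(\chi(z))$ for every character $\chi$.
\end{proof}

\section{Case $\alpha\le|1/p-1/2|$}

We first show that a single block can make the reciprocal arbitrarily large. As in the Wiener--Pitt phenomenon, the reason is that powers of a sum of polynomials in independent variables involve little cancellation.

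\begin{lemma}\label{step}
Let $u$ be a polynomial with $\|u\|_{H^\infty}\le\frac12$, let $\varphi$ be of the form \eqref{phi}, and let $E,N>0$. Then there are integers $d\ge1$ and $L_1\ge N$ with the following property. Suppose that polynomials $\psi_1,\dots,\psi_d$ satisfy
\begin{equation}\label{psi}
\psi_j(0)=0,\qquad\|\psi_j\|_r\ge\tfrac12,\qquad\|\psi_j\|_{H^\infty}\le\tfrac1{100},
\end{equation}
and put
$$
L_{j+1}=L_j(d\deg\psi_j+1),\qquad h(z)=\frac{24}d\sum_{j=1}^d\psi_j(z^{L_j}).
$$
Then $\|h\|_{H^\infty}\le\frac14$, and $\|(1-u-w\varphi h)^{-1}\|_r>E$ for some $w\in\T$.
\end{lemma}

\begin{proof}
The function $v=1/(1-u)$ is analytic near $\cD$, and $\frac23\le|v|\le2$ on $\cD$. Since $|\varphi|\ge\frac34$ on some arc of $\T$, the function $G=v^{d+1}\varphi^d$ satisfies
$$
\|G\|_r\ge\|G\|_2\ge c\,2^{-d}
$$
with $c>0$ independent of $d$. Fix $d$ so that $c\,2^{d-1}>E$. Write $G=G_1+G_2$, where $G_1$ contains the terms of degree less than $L_1$. Fix $L_1\ge N$ so large that $\|G_2\|_1\le\frac14\|G\|_r$.

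Now let the $\psi_j$ be given. The bound for $\|h\|_{H^\infty}$ is clear. Consider the polynomial $(\psi_1(z_1)+\dots+\psi_d(z_d))^d$. Because $\psi_j(0)=0$, its monomials that involve all $d$ variables add up to exactly $d!\prod_j\psi_j(z_j)$. By the choice of the $L_j$, the substitution $z_j=z^{L_j}$ sends distinct monomials of this polynomial to distinct powers of $z$. Hence
$$
\|h^d\|_r\ge\Bigl(\frac{24}d\Bigr)^d\,d!\,2^{-d}\ge\Bigl(\frac{12}e\Bigr)^d\ge4^d .
$$
As $h^d$ is a polynomial in $z^{L_1}$, \eqref{tensor} gives
$$
\|Gh^d\|_r\ge(\|G_1\|_r-\|G_2\|_1)\|h^d\|_r\ge\tfrac12\|G\|_r\,4^d>E .
$$
Finally, $|v\varphi h|\le\frac12$ on $\cD$. Expanding in a geometric series, we find
$$
Gh^d=\frac1{2\pi}\int_0^{2\pi}\frac{e^{-id\theta}}{1-u-e^{i\theta}\varphi h}\,\mathrm d\theta .
$$
Minkowski's inequality now yields the required $w$.
\end{proof}

\begin{propos}\label{recip}
For every $0<\varepsilon<1$, each of the sets
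\begin{gather*}
\{f\in M_p^+\cap\Lambda_a:\ \|1-f\|_{\Lambda_a}<\varepsilon\},\\
\Bigl\{f\in\bigcap_{1<q<\infty}M_q^+:\ \|1-f\|_{H^\infty}<\varepsilon\Bigr\}
\end{gather*}
contains a function $f$ with $1/f\notin\ell^r_A$.
\end{propos}

\begin{proof}
We construct $u_m=\sum_{l\le m}\varphi_lh_l$ with $\|h_l\|_{H^\infty}\le\frac14$ by induction, starting with $u_0=0$. By \eqref{phi2}, $\|u_m\|_{H^\infty}\le\frac12$.

At step $m$, choose $\varphi_m$ according to \eqref{adm}, and apply Lemma~\ref{step} with $u=u_{m-1}$, $\varphi=\varphi_m$, $E=m$ and $N=N_{m-1}$. The polynomials $\psi_j$ are specified below. Put $h_m=wh$, so that $\|(1-u_m)^{-1}\|_r>m$. Then take $N_m>\max(N_{m-1},\deg\varphi_mh_m)$ so large that the first $N_m$ Taylor coefficients of $(1-u_m)^{-1}$ already have $\ell^r$-norm greater than $m$.

Let $f=1-\sum_m\varphi_mh_m$. For $l>m$ the polynomial $h_l$ is divisible by $z^{N_m}$. Thus $1/f$ and $(1-u_m)^{-1}$ have the same first $N_m$ coefficients. It follows that $1/f\notin\ell^r_A$.

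For the first set, note that $L_j$ is known before $\psi_j$ is chosen. So we can take $\psi_j$ from Lemma~\ref{RS}, subject to \eqref{psi} and
$$
24\,\|\varphi_m\|_{\Lambda_a}L_j^a\|\psi_j\|_{\Lambda_a}<2^{-m}\varepsilon .
$$
Then $\|1-f\|_{\Lambda_a}<\varepsilon$. Also $\|h_m\|_{M_p}\le48$, and $f\in M_p^+$ by Lemma~\ref{blocks}(c).

For the second set, let all $\psi_j$, at all steps, equal one polynomial $\psi$ from Lemma~\ref{RS} with $\|\psi\|_{H^\infty}<\varepsilon/100$. Then $\|1-f\|_{H^\infty}\le48\|\psi\|_{H^\infty}<\varepsilon$. Also $\|h_m\|_{M_q}\le24\|\psi\|_1$ for all $m$ and $q$, so Lemma~\ref{blocks}(c) applies for every $1<q<\infty$.
\end{proof}

\section{Blocks with prescribed spectral behaviour}

The proof of Theorem~\ref{t3} needs two more tools. The first, which creates spectrum, gives contractions that have an almost fixed vector although their H\"older norm is arbitrarily small.

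\begin{propos}\label{fixed}
Let $\varphi$ be of the form \eqref{phi}, and let $\delta>0$. There are polynomials $b$ and $x$ such that
$$
\|b\|_{M_p}\le1,\qquad\|b\|_{\Lambda_a}<\delta,\qquad\|x\|_p=1,\qquad\|\varphi bx-x\|_p<\delta .
$$
\end{propos}

\begin{proof}
For a unit vector $x=\sum\xi_kz^k\in\ell^p_A$, let $x^*=\sum|\xi_k|^{p-2}\bar\xi_kz^k$ be its norming functional. Let
$$
\nu(\psi)=\sup_{\|x\|_p=1}|\langle\psi x,x^*\rangle|
$$
be the numerical radius of multiplication by $\psi$. Since $x\mapsto x^*$ is continuous, the supremum may be taken over polynomials. The theorems of Bohnenblust--Karlin and Lumer (see \cite{BD}) give
$$
\|\psi\|_{M_p}\le e\,\nu(\psi),\qquad\|e^{\psi}\|_{M_p}\le e^{\nu(\psi)} .
$$
By the first inequality and Lemma~\ref{RS}, there are polynomials $\psi$ with $\psi(0)=0$, $\nu(\psi)=1$ and arbitrarily small $\Lambda_a$-norm. For each of them and $0<\tau\le1$,
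\begin{equation}\label{tau}
\|1+\tau\psi\|_{M_p}\le e^\tau+\sum_{k\ge2}\frac{(e\tau)^k}{k!}\le1+\tau+13\tau^2 .
\end{equation}

Write $\varphi=k^{-1}\sum_{i<k}(\bar\zeta z)^i$. The unit vector $x_0=l^{-1/p}\sum_{i<l}(\bar\zeta z)^i$ satisfies $\|\varphi x_0-x_0\|_p\le(2k/l)^{1/p}$. Fix $l$ so that this is less than $\delta/2$, and fix an integer $L_1>\deg\varphi x_0$.

Let $d$ be large and $\tau=d^{-2/3}$. For $j=1,\dots,d$ in turn, choose a polynomial $\psi_j$ as above with $L_j^a\|\psi_j\|_{\Lambda_a}\le d^{-2}$. After multiplying $\psi_j$ by a unimodular constant, we can find a polynomial $x_j$ with $\|x_j\|_p=1$ and $\langle\psi_jx_j,x_j^*\rangle\ge1-\tau$. Put $L_{j+1}=L_j(\deg\psi_jx_j+1)$. Define
$$
\beta(z)=\prod_{j=1}^d\frac{1+\tau\psi_j(z^{L_j})}{1+\tau+13\tau^2},\qquad y(z)=\prod_{j=1}^dx_j(z^{L_j}).
$$
By \eqref{tau}, $\|\beta\|_{M_p}\le1$. By \eqref{tensor}, $\|y\|_p=1$. Also $y^*=\prod_jx_j^*(z^{L_j})$, so that
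$$
\langle\beta y,y^*\rangle\ge\Bigl(\frac{1+\tau-\tau^2}{1+\tau+13\tau^2}\Bigr)^d\ge1-14d\tau^2=1-14d^{-1/3}.
$$
Thus $\|\beta y+y\|_p\to2$ as $d\to\infty$, and the uniform convexity of $\ell^p$ gives $\|\beta y-y\|_p\to0$.

On the other hand, $0<\beta(0)\le(1+d\tau)^{-1}\le d^{-1/3}$. The polynomial $b=(\beta-\beta(0))/(1+\beta(0))$ satisfies
$$
\|b\|_{M_p}\le1,\qquad\|b-\beta\|_{M_p}\le2d^{-1/3},\qquad\|b\|_{\Lambda_a}\le(1+d^{-2})^d-1 .
$$
For large $d$ we therefore have $\|b\|_{\Lambda_a}<\delta$ and $\|by-y\|_p<\delta/2$. Put $x=x_0y$. Both $b$ and $y$ are polynomials in $z^{L_1}$, and
$$
\varphi bx-x=\varphi x_0\,(by-y)+(\varphi x_0-x_0)\,y .
$$
So \eqref{tensor} gives $\|x\|_p=1$ and $\|\varphi bx-x\|_p<\delta$.
\end{proof}

The second tool prevents unwanted spectrum. It relies on the following theorem of Doust \cite{D}, which comes from the unconditionality of monotone decompositions of $L^p$ \cite{DO}. {\it Let $T$ be a bounded operator on a space $L^p(\mu)$, $1<p<\infty$, such that
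\begin{equation}\label{AC}
\|G(T)\|\le|G(0)|+\int_0^1|G'(t)|\,dt
\end{equation}
for all polynomials $G$. Then $T$ is scalar-type spectral with spectrum in $[0,1]$. In particular, $\|G(T)\|\le\kappa_0\max_{[0,1]}|G|$ with $\kappa_0$ independent of $G$.} (The version with $|G(1)|$ in \eqref{AC} is equivalent to this one, by passing to $I-T$.)

\begin{propos}\label{calculus}
There is a constant $\kappa=\kappa(p)$ with the following property. For every $D\in\mathbb N$ there is a polynomial $s$ with $s(0)=0$ and $s(1)=1$ such that, whenever $G$ is a polynomial with $G(0)=0$ and $\deg G\le D$, the polynomial $G^\flat(w):=G(s(w))/w$ satisfies
$$
\|G^\flat(c)\|_{M_p}\le\kappa\max_{[0,1]}|G|\qquad\text{for all $c\in M_p^+$ with }\|c\|_{M_p}\le1 .
$$
\end{propos}

\begin{proof}
For $J\ge2$ put
$$
E_j(w)=J^{-j}\sum_{i=1}^{J^j}w^i\quad(1\le j\le J),\qquad s_J=\frac1J\sum_{j=1}^JE_j .
$$
Then $s_J(0)=0$, $s_J(1)=\|s_J\|_1=1$ and $\|(1-w)s_J\|_1\le2/J$. We claim that, for every polynomial $G$,
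\begin{equation}\label{Riemann}
\Bigl\|G(s_J)-G(0)-\sum_{j=1}^J\Bigl(G\bigl(\tfrac jJ\bigr)-G\bigl(\tfrac{j-1}J\bigr)\Bigr)E_j\Bigr\|_1\to0,\qquad J\to\infty.
\end{equation}
It is enough to take $G(t)=t^k$, $k\ge1$. The polynomial inside the norm is then the mean of $E_{j_1}\cdots E_{j_k}-E_j$, where $j=\max(j_1,\dots,j_k)$, over all $J^k$ tuples. The proportion of tuples with a repeated entry is at most $k^2/J$, and each difference has norm at most $2$. For any other tuple, the product of the factors different from $E_j$ is a convex combination of powers $w^i$ with $i\le kJ^{j-1}$. For these powers $\|w^iE_j-E_j\|_1\le2k/J$. This proves \eqref{Riemann}.

Let $X$ be the $\ell^p$-sum of copies of $\ell^p_A$ indexed by the unit ball of $M_p^+$. Let $U$ act on the copy with index $c$ as multiplication by $c$. For every polynomial $Q$,
$$
\|Q(U)\|=\sup_{\|c\|_{M_p}\le1}\|Q(c)\|_{M_p}\le\|Q\|_1 .
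$$
Fix a free ultrafilter $\mathcal U$ on the integers $J\ge2$. The ultrapower $X_{\mathcal U}$ is isometric to a space $L^p(\mu)$ (see \cite{He}). The operator $T$ induced on it by the sequence $(s_J(U))_J$ satisfies $\|G(T)\|=\lim_{\mathcal U}\|G(s_J(U))\|$. By \eqref{Riemann}, $T$ satisfies \eqref{AC}. Doust's theorem gives
$$
\lim_{\mathcal U}\|G(s_J(U))\|\le\kappa_0\max_{[0,1]}|G| .
$$

On the finite-dimensional space of polynomials of degree at most $D$, the seminorms $G\mapsto\|G(s_J(U))\|$ are dominated by $\|G\|_1$, and hence equicontinuous. Their convergence along $\mathcal U$ is therefore uniform on bounded sets. So there are arbitrarily large $J$ such that
$$
\|G(s_J(U))\|\le(\kappa_0+1)\max_{[0,1]}|G|\qquad\text{whenever }\deg G\le D .
$$
Let $s=s_J$ and $G(0)=0$. Then $G^\flat-G(s)=(1-w)G^\flat$, and
$$
\|(1-w)G^\flat\|_1=\|(1-w)G(s)\|_1\le2\|G\|_1/J .
$$
If $J$ is large in terms of $D$, this is at most $\max_{[0,1]}|G|$. Thus $\kappa=\kappa_0+2$ works.
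\end{proof}

\section{Proofs of the main results}

In Theorem~\ref{t1}, the implication $(iv)\Rightarrow(i)$ is Proposition~\ref{smooth}. The implications $(i)\Rightarrow(ii)\Rightarrow(iii)$ are clear from \eqref{norms}. If $\alpha\le a$, then $\Lambda_a\subset\Lambda_\alpha$, and Proposition~\ref{recip} shows that $(iii)$ fails. Theorem~\ref{t2} is the second case of Proposition~\ref{recip} with $p=r$.

\begin{proof}[Proof of Theorem~\ref{t3}]
After a translation, $g(1)=0\in K$. Choose $\mu_m\in K$, $m\ge1$, so that every point of $K$ is the limit of a subsequence. The open $1/m$-neighbourhood $K_m$ of $K$ is connected, so it contains a path from $0$ to $\mu_m$. Taking a Bernstein polynomial of this path, we get a polynomial map $\gamma_m=(\gamma_{m,1},\dots,\gamma_{m,n})$ with
$$
\gamma_m([0,1])\subset K_m,\qquad\gamma_m(0)=0,\qquad\gamma_m(1)=\mu_m .
$$

Let $\mathcal P$ be the algebra of polynomials in $\lambda_1,\dots,\lambda_n,\bar\lambda_1,\dots,\bar\lambda_n$ without constant term. For $P\in\mathcal P$, let $G_{m,P}$ be the polynomial in one variable that equals $P(\gamma_m(t))$ for real $t$. Then $G_{m,P}(0)=0$, and $P\mapsto G_{m,P}$ is an algebra homomorphism. Take $s_m$ from Proposition~\ref{calculus}, with $D$ so large that $\deg G_{m,P}\le D$ whenever $\deg P\le m$. Since $s_m(1)=1$, there are polynomials $Q_{m,j}$ with
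$$
\gamma_{m,j}(s_m(w))-\mu_{m,j}=Q_{m,j}(w)(w-1),\qquad1\le j\le n .
$$

{\it Construction of $f$.} At step $m$, choose $\varphi_m$ according to \eqref{adm}. Take $b_m$ and $x_m$ from Proposition~\ref{fixed}, with $\delta$ so small that $c_m:=\varphi_mb_m$ satisfies, for all $j$,
\begin{gather}
(1+\|Q_{m,j}\|_1)\,\|c_mx_m-x_m\|_p\le\frac1{2m},\label{c1}\\
\|\gamma_{m,j}(s_m(c_m))\|_{\Lambda_a}<2^{-m}\varepsilon .\label{c2}
\end{gather}
Condition \eqref{c2} can be met because $\gamma_{m,j}\circ s_m$ has no constant term and $\|c_m\|_{\Lambda_a}\le\delta\|\varphi_m\|_{\Lambda_a}$. Put
$$
F_m(P)=G_{m,P}(s_m(c_m))=\varphi_m\cdot b_m\,G_{m,P}^\flat(c_m),\qquad P\in\mathcal P,
$$
where $G^\flat_{m,P}$ is formed with $s_m$. The map $F_m$ is an algebra homomorphism, and each $F_m(P)$ is a polynomial vanishing at $z=1$. Finally, take $N_m>N_{m-1}$ so large that $c_m$ and all $F_m(P)$ with $\deg P\le m$ are blocks of order $m$.

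By Proposition~\ref{calculus},
\begin{equation}\label{hbound}
\|b_m\,G_{m,P}^\flat(c_m)\|_{M_p}\le\kappa\sup_{K_m}|P|,\qquad m\ge\deg P .
\end{equation}
Lemma~\ref{blocks}(c) now shows that $\Phi_k(P):=\sum_{m\ge k}F_m(P)$ belongs to $M_p^+$ for all $k\ge1$, and that
\begin{equation}\label{Phi}
\|\Phi_k(P)\|_{M_p}\le C_p\kappa\sup_{K_k}|P|,\qquad k\ge\deg P .
\end{equation}
Define $f_j=g_j+\Phi_1(\lambda_j)$. By \eqref{c2}, $f_j\in M_p^+\cap\Lambda_a$ and $\|f_j-g_j\|_{\Lambda_a}<\varepsilon$.

{\it The spectrum contains $f(\cD)\cup K$.} Only $K$ needs attention. Put $y_m=c_mx_m$, so that $\frac12\le\|y_m\|_p\le1$ by \eqref{c1}. We have
$$
(f_j-\mu_{m,j})y_m=g_jc_mx_m+\sum_{l\ne m}F_l(\lambda_j)c_mx_m+Q_{m,j}(c_m)\,c_m\,(c_mx_m-x_m).
$$
The polynomial $g_j$ is divisible by $1-z$, so the first term has norm $\lesssim2^{-m}$ by Lemma~\ref{blocks}(a). The second has norm $\lesssim m2^{-m}$ by Lemma~\ref{blocks}(b) and \eqref{hbound}. The third has norm at most $1/(2m)$ by \eqref{c1}.

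Given $\mu\in K$, pass to a subsequence along which $\mu_m\to\mu$. Then $(f-\mu)y_m\to0$ in $(\ell^p_A)^n$, while $\|y_m\|_p\ge\frac12$. Hence the components of $f-\mu$ cannot generate $M_p^+$ as an ideal, that is, $\mu\in\sigma(f;M_p^+)$.

{\it The spectrum is contained in $f(\cD)\cup K$.} Let $\chi$ be a character, and put $w=\chi(z)\in\cD$. By Lemma~\ref{blocks}(a), the series of polynomials $\sum_m(1-z)F_m(\lambda_j)$ converges in the norm of $M_p^+$. Therefore
$$
(1-w)\chi(f_j)=(1-w)f_j(w).
$$
If $w\ne1$, we get $(\chi(f_j))_j=f(w)\in f(\cD)$.

Now let $w=1$. Then $\chi$ annihilates $g_j$ and all $F_m(P)$. So the linear functional $\Theta(P):=\chi(\Phi_k(P))$ does not depend on $k$, and $\chi(f_j)=\Theta(\lambda_j)$. Letting $k\to\infty$ in \eqref{Phi}, we obtain
\begin{equation}\label{Theta}
|\Theta(P)|\le C_p\kappa\max_K|P|,\qquad P\in\mathcal P .
\end{equation}
Since each $F_m$ is multiplicative, for $P,R\in\mathcal P$ we have
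$$
\Phi_k(P)\Phi_k(R)-\Phi_k(PR)=\sum_{l,m\ge k,\ l\ne m}F_l(P)F_m(R).
$$
For large $k$, Lemma~\ref{blocks}(b) and \eqref{hbound} bound the $M_p^+$-norm of the right-hand side by a constant times $\sum_{m\ge k}m2^{-m}$, which tends to $0$. Hence $\Theta(PR)=\Theta(P)\Theta(R)$.

Set $\Theta(1)=1$. In view of \eqref{Theta}, the inclusion $0\in K$ and the Stone--Weierstrass theorem, $\Theta$ defines a character of $C(K)$. It is therefore the evaluation at a point of $K$. Thus $(\chi(f_j))_j=(\Theta(\lambda_j))_j\in K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
The spectrum of a nonconstant $f\in M_p^+$ contains the open set $f(\D)$. It is connected, since otherwise the Riesz functional calculus would produce an idempotent in $M_p^+$ other than $0$ and $1$.

Conversely, let $K$ be compact and connected, and let $\Delta\subset K$ be an open disk. Choose $\lambda_0$ and $\varepsilon>0$ with $\{|\lambda-\lambda_0|\le3\varepsilon\}\subset\Delta$. Apply Theorem~\ref{t3} to $g(z)=\lambda_0+2\varepsilon z$. The resulting $f$ satisfies $|f(1)-f(-1)|\ge2\varepsilon$, so it is nonconstant. Also $f(\cD)\subset\Delta$, whence $\sigma(f;M_p^+)=K$.
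\end{proof}

\section{Some final remarks and examples}

\begin{example}
For $p=1$ and $p=2$ the spectrum of a nonconstant multiplier is the closure of a domain, so it is never equal to $\cD\cup[1,2]$. By Theorem~\ref{t4}, this set is a spectrum for every other $p\in(1,\infty)$. So is the union of $\cD$ with any continuum that meets it, even one containing no arcs.
\end{example}

\begin{example}
Equation \eqref{bezout} may be unsolvable although each of the data, taken alone, has the expected spectrum. Apply Theorem~\ref{t3} with
$$
g_1=g_2=z(1-z),\qquad K=\{0\}\times[0,\tfrac1{10}],\qquad\varepsilon=\tfrac1{40}.
$$
On the circle $|z|=\frac12$ we have $|g_j|\ge\frac14$. By Rouch\'e's theorem, $f_j(\D)\supset[0,\frac1{10}]$. Projecting the joint spectrum, we get $\sigma(f_j;M_p^+)=f_j(\cD)$ for $j=1,2$. Since $|f_1-f_2|<\frac1{20}$, the functions $f_1$ and $f_2-\frac1{10}$ are corona data. They generate a proper ideal, because $(0,\frac1{10})\in K$.
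\end{example}

\begin{remark}
The two examples in Proposition~\ref{recip} cannot be merged into one. Suppose that $f$ is continuous in $\cD$ and belongs to $M_q^+$ for some $q$ with $|1/q-1/2|>a$. Its Fej\'er means are bounded in $M_q^+$ and converge uniformly, so by interpolation they converge in $M_p^+$. As in Proposition~\ref{smooth}, this gives $\sigma(f;M_p^+)=f(\cD)$.

Likewise, the function in Theorem~\ref{t2} has to depend on $r$. Indeed, interpolation shows that $\|1-f\|_{M_q}<1$ for all $q$ sufficiently close to $2$, and then $1/f\in M_q^+$.
\end{remark}

\end{document}
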